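\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\dd}{\mathfrak d}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{\Large\bf Optimal annular decay for locally compact groups of polynomial growth and periodic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
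\noindent We consider a compactly generated locally compact group of polynomial growth, with a proper, left-invariant, roughly geodesic distance. We prove that the unit annulus at radius $r$ carries at most a fraction $C/r$ of the Haar measure of the ball. The same holds, with the same constant, for the distance from an arbitrary bounded set. Thus the annular decay estimate of Colding--Minicozzi and Tessera holds on these groups with the optimal exponent $1$. No regularity of the limit norm is assumed. The result applies to Riemannian nilpotent covers, and to solvable groups whose volume asymptotics converge arbitrarily slowly.
\end{abstract}

\section{Introduction}

The size of spheres measures how close balls are to being invariant, and for this reason it is a basic quantity in geometric group theory and in ergodic theory. Let $\cG$ be a locally compact group with Haar measure $\mu$, generated by a compact symmetric neighbourhood $U$ of the identity. If $\cG$ has polynomial growth, then $\mu(U^n)\sim c\,n^{\dd}$ for an integer $\dd$, by theorems of Pansu \cite{Pa} and Breuillard \cite{Br}. Tessera \cite{Te} proved that
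\begin{equation}\label{decay}
\mu(U^{n+1}\setminus U^n)\le C n^{-\delta}\mu(U^n)
\end{equation}
for some $\delta>0$. His argument, like the earlier one of Colding and Minicozzi \cite{CM}, works in general doubling length spaces and gives a small exponent. In this paper we determine the best exponent: \eqref{decay} always holds with $\delta=1$. We prove this for all periodic roughly geodesic metrics.

The previous improvements of \eqref{decay} come from error terms in the volume asymptotics of finitely generated groups. For nilpotent groups of step two, Stoll \cite{St} obtained the error $O(n^{\dd-1})$, hence $\delta=1$. In step $s\ge3$, Breuillard and Le Donne \cite{BLD} obtained $\delta=2/(3s)$, and Gianella \cite{Gi} obtained $\delta=1/s$. Bodart \cite{Bo} gave explicit exponents for virtually nilpotent groups. In the finitely generated nilpotent case, $\delta=1$ is predicted by the folklore conjecture, recorded in \cite{BLD}, that the error is always $O(n^{\dd-1})$. We make no claim about that conjecture.

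For general groups this route is closed. Breuillard \cite{Br} showed that in $\R^2\rtimes\mathbb Z$, with a suitable irrational rotation, the volume asymptotics converge arbitrarily slowly. There is a second difficulty. The limit norm of a finite generating set is polyhedral, but for a compact generating set or a periodic Riemannian metric no such structure is available. The argument has to work for every convex body, with uniform constants.

Our approach is local. We compare the density of the distribution of the distance function on windows of lengths $w$ and $2w$, with an error that is summable over the scales. To do this we push a window to a lower level by right translations, which preserve the measure. The translations have to depend on the point, so the issue is injectivity. We obtain it by showing that, at most points, the direction of descent may be commuted past all other directions at a bounded cost.

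This has two parts. First, from every point the distance decreases at unit speed, up to a bounded error, along a well distributed set of points of a one-parameter subgroup. Here we correct endpoints one layer at a time by inserting short curves, a technique of Leonardi--Monti \cite{LM} and Hakavuori--Le Donne \cite{HL}. Second, these subgroups force the exceptional points to avoid a family of cones, and a covering argument shows that such points are rare.

The plan of the paper is the following. Section 2 fixes the notation. Section 3 states the main theorem and a local inequality on a free Carnot group. Section 4 constructs the one-parameter subgroups. Section 5 contains two covering lemmas, which are used in Section 6 to bound the exceptional set. Section 7 proves the local inequality and the main theorem. The Appendix (Section 8) proves two technical lemmas.

\section{Preliminaries: free Carnot groups.}

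Let $G$ be the free nilpotent Lie group of step $s\ge2$ on generators $X_0,\dots,X_k$, $k\ge1$, which span the first layer $V_1$. We identify $G$ with its Lie algebra $\g$ by the exponential map, and write $e^Y$ when we want to stress the group law. We fix a Euclidean norm $\|\cdot\|$ for which the generators are orthonormal and different multidegrees are orthogonal.

A curve is \emph{horizontal} if its left-invariant velocity lies in $V_1$. Let $|\cdot|$ be the Carnot--Carath\'eodory norm, $B(r)$ its balls and $\delta_r$ the dilations. The Haar measure satisfies $\vol B(r)=cr^Q$, and
\[
|g|\le C\max(\|g\|,\|g\|^{1/s}),\qquad \|g\|\le C\max(|g|,|g|^s).
\]
Let $h:G\to\R$ be the $X_0$-coordinate, which is a homomorphism. Put $V=\ker h$ and $Q_r=B(r)\cap V$. For $W\subset V_1$, let $I(W)$ be the ideal generated by $W$; it is also a normal subgroup. Every linear automorphism of $V_1$ extends to an automorphism of $G$.

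\begin{lemma}\label{access}
Let $\Sigma$ be the set of endpoints of horizontal curves from the identity with velocity $X_0+\sum_{j\ge1}\alpha_j(t)X_j$, $|\alpha_j|\le1$. Then $\Sigma$ has an interior point $g_0\in I(X_0)$ whose first-layer component is $X_0$.
\end{lemma}
\begin{proof}
The reachable set of a bracket-generating control system has nonempty interior \cite{Kr}. Take a curve ending at an interior point, and continue it with the controls $-\alpha_j$ run in reverse order. The new endpoint is interior, because $\Sigma$ is a semigroup, and it is trivial modulo $I(X_0)$. Finally, $\Sigma$ is invariant under dilations.
\end{proof}

We use three more standard facts.
\begin{itemize}
\item A nilpotent Lie group with dilations of weights at least $1$ has a symmetric subadditive homogeneous norm whose unit ball is a Euclidean ball \cite{HS}.
\item For scales $\rho_i$ in geometric progression with large ratio, $G$ has nested Borel partitions whose cells of level $i$ have diameter at most $C\rho_i$ and contain a ball of radius $c\rho_i$ \cite{Ch}.
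\item If $P\ge0$ is a polynomial on a compact real algebraic set, then the distance to its zero set in that set is at most $CP^{c}$, provided the zero set is nonempty (\L ojasiewicz's inequality, \cite{BCR}).
\end{itemize}

We write $t^{[j]}=\exp((\log t)^j)$, so that $(t^{[i]})^{[j]}=t^{[ij]}$. Integer parts of large numbers are omitted. The subsets of $G$ defined below are universally measurable, being built from analytic sets. Whenever we choose data at each point of a set, we use measurable selection and discard a null set, so that the choice is Borel.

\section{Statement of the problem.}

We make the following assumptions on the group $\cG$ and on $d:\cG\times\cG\to[0,\infty)$.
\begin{description}
\item[(H1)] $\cG$ is locally compact, compactly generated and of polynomial growth.
\item[(H2)] $d$ is a left-invariant pseudo-metric whose bounded sets are exactly the relatively compact sets.
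\item[(H3)] There is $C$ such that any $x,y$ are joined by a family $(x_t)_{0\le t\le d(x,y)}$ with $\big|d(x_t,x_{t'})-|t-t'|\big|\le C$.
\end{description}

\begin{example}{\rm
Assumptions {\bf(H2)}--{\bf(H3)} hold for word metrics and for left-invariant Riemannian or sub-Finsler metrics. They also hold for $d(g,g')=d_X(go,g'o)$, when $\cG$ acts continuously, properly and cocompactly by isometries on a proper geodesic space $X$.}
\end{example}

\begin{theorem}\label{main}
Under {\bf(H1)}--{\bf(H3)} there is $C=C(\cG,d)$ with the following property. If $E\subset\cG$ is nonempty and bounded and $\varphi=d(E,\cdot)$ is measurable, then
\[
\mu\{r\le\varphi<r+1\}\le\frac Cr\,\mu\{\varphi\le r\}\qquad\text{for all }r\ge C.
\]
\end{theorem}

\begin{corollary}
\begin{enumerate}
\item If $\cG$ is noncompact, of growth degree $\dd$, and $U$ is a compact symmetric generating neighbourhood of the identity, then
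\[
c\,n^{\dd-1}\le\mu(U^{n+1}\setminus U^n)\le C n^{\dd-1}\qquad(n\ge1).
\]
\item In a Galois cover of a closed Riemannian manifold whose deck group has polynomial growth of degree $\dd$, the unit annulus at radius $r\ge1$ has volume at most $Cr^{\dd-1}$.
\end{enumerate}
\end{corollary}
\begin{proof}
The upper bounds follow from Theorem \ref{main} with $E$ a point; in part 2 we cover the annulus by translates of a fundamental domain. The lower bound is classical. If $g$ has word length $2n+1$, then
$\mu(U^n)=\mu(U^ng\setminus U^n)\le(2n+1)\mu(U^{n+1}\setminus U^n)$.
\end{proof}

We shall deduce Theorem \ref{main} from a statement on $G$. Fix $C_0\ge1$ and a compact convex set $\cB\subset V_1\cap\{h=1\}$ of vectors of norm at most $C_0$. The \emph{defect} of a horizontal curve with velocity $\alpha$ is $\int\dist(\alpha,\R_+\cB)\,dt$. We consider Borel functions $u:G\to\R$ with two properties.
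\begin{description}
\item[(U1)] If $|x|\le L^2$ and a horizontal curve of length at most $L^2$ joins $x$ to $xg$, then $u(xg)\le u(x)+h(g)+C_0\cdot\text{defect}+1$.
\item[(U2)] If $|x|\le L$, there is a horizontal curve $\gamma:[0,L]\to G$ from the identity, with velocity $-\alpha(t)\in-\cB$, such that $u(x\gamma(L))\le u(x)-L+1$.
\end{description}
In particular $|u(xg)-u(x)|\le C|g|+1$ in the range we use. Put $m_R(J)=\vol\{x\in B(R):u(x)\in J\}$.

\begin{theorem}\label{local}
There are $m_0$ and $K_0$, depending only on $k,s,C_0$, such that the following holds. Let $K\ge K_0$, $L=K^{[m_0]}$, $R=\sqrt L$ and $w=K^{1/4}$. If $u$ satisfies {\bf(U1)}--{\bf(U2)}, then for all $n\in\R$
\begin{multline}\label{localineq}
(2-2K^{-1/10})\,m_R\big([n,n+w)\big)\le m_{R+K}\big([n-w-K^{1/8},n+w)\big)\\
+w\sum_D\frac{m_{2R}\big([n-D^{[4]},n+D^{[4]}]\big)}{D\cdot D^{[4]}}.
\end{multline}
The sum runs over the powers of two $D\ge K$ with $D^{[5]}\le R$.
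\end{theorem}

Until this theorem is proved, $K$ is large and all constants depend only on $k,s,C_0$.

\section{Descent along one-parameter subgroups.}

\begin{definition}\label{regular}
A point $x$ is \emph{$D$-regular} if there are $\omega\in\cB$, a subspace $W\subset V_1$ containing $\omega$, and $\Omega\in\omega+(I(W)\cap[\g,\g])$ with $\|\Omega\|\le D$, such that:
\begin{description}
\item[(R1)] $\omega+y\in\cB$ for all $y\in W\cap V$ with $\|y\|\le1/D$;
\item[(R2)] for each $r\in[D,D^{[4]}]$ there is $r'$ with $|r-r'|\le D$ and $u(xe^{-r'\Omega})\le u(x)-r'+C_1$.
\end{description}
\end{definition}

The constant $C_1$ is fixed by the next proposition. It is essential that it does not depend on $D$.

\begin{proposition}\label{rays}
If $m_0$ and $C_1$ are large enough, every $x\in B(R)$ is $D$-regular for some power of two $D\ge K$ with $D^{[5]}\le R$.
\end{proposition}

Fix $x$ and the curve $\gamma$ of {\bf(U2)}. The first step, proved in the Appendix, is to find a subgroup that stays close to $\gamma$ and in which $\gamma$ is nondegenerate.

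\begin{lemma}\label{descent}
For each $f:\mathbb N\to\mathbb N$ there is $m_1$ such that, for $m_0\ge m_1$ and $K$ large, one can find $b\le m_1$, $D\ge K$ with $D^{[f(b)]}\le K^{[m_1]}$, and a connected subgroup $Z$ with Lie algebra $\z$, such that:
\begin{enumerate}
\item[(a)] on $[0,D^{[f(b)]}]$ we have $\gamma=\zeta\beta$, with $\zeta$ a continuous curve in $Z$ and $|\beta|\le D$;
\item[(b)] the nonzero singular values of the iterated bracket maps $\z^{\otimes j}\to\g$, $j\le s$, are at least $1/D$;
\item[(c)] if $\tau\ge D$ and $\tau^{[b]}\le D^{[f(b)]}$, each unit linear form $\ell$ on $\z$ vanishing on $[\z,\z]$ satisfies $|\ell(\zeta(t))|\ge\tau$ for some $t\le\tau^{[b]}$.
\end{enumerate}
\end{lemma}

In this section $O(1)$ may depend on $b$, but not on $f$. All the times we use are at most $D^{[O(1)]}$. We choose $f(b)$ larger than these exponents, and then $m_0=6m_1$.

Consider at most $R$ triples $(t_i,t_i',c_i)$, with times in $[0,R]$, $t_i'\ge t_{i+1}$ and $|c_i|\le1$, and put
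\[
\xi=\gamma(t_1)c_1\gamma(t_1')^{-1}\cdot\gamma(t_2)c_2\gamma(t_2')^{-1}\cdots .
\]
Start from $x\gamma(L)$ and follow the increments of $\gamma$ in decreasing time. At time $t_i$, insert a shortest curve representing $c_i$ and resume from time $t_i'$. The resulting curve ends at $x\xi$, so {\bf(U1)} and {\bf(U2)} give
\begin{equation}\label{surgery}
u(x\xi)\le u(x)+h(\xi)+2+C_0\textstyle\sum_i|c_i|.
\end{equation}
We call $\sum|c_i|$ the \emph{cost}. We use two kinds of factors:
\begin{itemize}
\item an \emph{insertion} $\zeta(t)e^Y\zeta(t)^{-1}$ with $Y\in\z$, for which $t'=t$ and $c=\beta(t)^{-1}e^Y\beta(t)$;
\item a \emph{jump} $\zeta(t)\zeta(t')^{-1}$, for which $c=\beta(t)^{-1}\beta(t')$.
\end{itemize}

A bar denotes the projection to $\z/[\z,\z]$, whose dimension is $l$. Given $\tau\ge D$, apply (c) with $\tau^{5s}$. Since $\|\zeta(t)\|\le C\tau^s$ for $t\le\tau$, the times it provides exceed $\tau$. Maximize the determinant of $l$ chords issued from $\bar\zeta(\tau)$. We get times $\tau=t_0<t_1<\dots<t_l\le\tau^{[O(1)]}$ such that $e_i=\bar\zeta(t_i)-\bar\zeta(t_0)$ is a basis whose sup-norm $\|\cdot\|_*$ satisfies
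\begin{equation}\label{basis}
\|\bar\zeta(t)-\bar\zeta(t_0)\|_*\le1\quad(t_0\le t\le t_l),\qquad \|\bar Y\|_*\le2\tau^{-5s}\|Y\|\quad(Y\in\z).
\end{equation}

\begin{lemma}\label{commutators}
If $\tau\ge D$, every $\xi\in[Z,Z]$ with $\|\xi\|\le\tau$ is an ordered product of boundedly many insertions at times in $[\tau,\tau^{[O(1)]}]$, of total cost at most $C/\tau$.
\end{lemma}
\begin{proof}
Let $\z_j$ be the lower central series. We argue by descending induction on $j\ge2$, for $\xi\in\z_j$. By (b) and \eqref{basis},
\[
\xi\equiv\sum_{i=1}^l[\zeta(t_i)-\zeta(t_0),Y_i]\pmod{\z_{j+1}},\qquad Y_i\in\z_{j-1},\quad\|Y_i\|\le C\tau^{2-5s}.
\]
Insert $e^{Y_i}$ at $t_i$ for $i\ge1$, and $(e^{Y_l}\cdots e^{Y_1})^{-1}$ at $t_0$. Conjugation by $\beta$ multiplies Euclidean norms by at most $CD^s$, so the cost is at most $C/\tau$.

Modulo $\z_{j+1}$ we have $\zeta e^Y\zeta^{-1}\equiv e^Ye^{[\zeta,Y]}$, and the last factor is central. Hence the product $P$ of the insertions is congruent to $\xi$. Write $\xi=\xi'P$, with $\xi'\in\z_{j+1}$ of norm at most $\tau^{[O(1)]}$. The induction hypothesis represents $\xi'$ using times beyond $t_l$.
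\end{proof}

Arbitrary jumps would now give every element of $Z$ in a large ball, but at a cost of order $D$. The next lemma obtains enough elements at a bounded cost.

\begin{lemma}\label{jumps}
There is $N_0=N_0(k,s)$ such that the following holds. Let $\tau_0\in[D,D^{[O(1)]}]$ be a power of two, and let $\Omega'\in\z$ with $\|\Omega'\|\le\tau_0$. Then there is a power of two $\tau\in[\tau_0,\tau_0^{[N_0]}]$ such that each $r\in[0,\tau^{[4]}]$ is within $\tau$ of some $r'$ with
\[
u(xe^{-r'\Omega'})\le u(x)-r'h(\Omega')+3.
\]
\end{lemma}
\begin{proof}
Let $\tau_{i+1}$ be the least power of two above $\tau_i^{[5]}$, for $i<N_1$, where $N_1$ is chosen in Step 3. We use the basis \eqref{basis} associated with $\tau_{N_1}$. The \emph{chord} of a time interval is the increment of $\bar\zeta$ over it.

\emph{Step 1.} We claim that there are $D$ families of $l$ subintervals of $[t_0,t_l]$, all with disjoint interiors, such that the chords of each family have determinant at least $D^{-C}$ in absolute value.

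We choose the intervals one by one. Each will lie inside some $[t_{i-1},t_i]$ and have a chord of norm at most $\eta=1/(2l^2D)$. Let $\ell$ vanish on the chords already in the current family, with $\max_i|\ell(e_i)|=1$. The intervals used so far contribute at most $1/2$ to any $\ell(e_i)$. Their complement, cut at the $t_i$, has at most $2lD$ components. Hence $\ell\circ\bar\zeta$ varies by at least $1/(4lD)$ on one component.

By \eqref{basis} the curve lies in $(2/\eta)^l$ cubes of side $\eta$. The values of $\ell\circ\bar\zeta$ on that component fill an interval. So two of its times give points in one cube whose $\ell$-values differ by at least $D^{-C}$. We take the interval between these two times.

\emph{Step 2.} Fix a family $[a_i,b_i]$, $i\le l$, and let $\Lambda$ be the lattice spanned by its chords. The map
\[
(\theta_i)\in\textstyle\prod_i[a_i,b_i]\longmapsto\sum_i\big(\bar\zeta(\theta_i)-\bar\zeta(a_i)\big)\pmod\Lambda
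\]
induces a map of tori of degree $\pm1$, so it is onto. For each integer $r\in[0,\tau_{N_1})$ we can therefore write
\[
r\bar\Omega'=\textstyle\sum_i\big(\bar\zeta(\theta_i(r))-\bar\zeta(a_i)\big)+\lambda(r),\qquad\lambda(r)\in\Lambda.
\]
Since $\|r\bar\Omega'\|_*\le1$, the vector $\lambda(r)$ takes at most $D^C$ values. Partition $B(D)$ into $D^C$ sets of diameter at most $D^{-2}$. Colour $r$ by $\lambda(r)$ and by the sets containing the points $\beta(\theta_i(r))$.

There are at most $D^{C}$ colours, with $C$ independent of $N_1$. If $r_1,r_2$ have the same colour, then $(r_1-r_2)\bar\Omega'$ is the class of a product of $l$ jumps, one in each interval of the family, each of cost at most $D^{-2}$. We say that the family \emph{realizes} $r_1-r_2$.

\emph{Step 3.} Put $\sigma=D^{-1/3}$, and choose $N_1$ so that there are at most $\sigma^{-N_1}$ colours. For one family, let $n_i$ count the intervals of the $\tau_i$-grid that meet its largest colour class. Then $n_{N_1}=1$ and $n_0\ge\sigma^{N_1}\tau_{N_1}/\tau_0$. Hence, for some $i$,
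\[
n_i/n_{i+1}\ge\sigma M,\qquad M=\tau_{i+1}/\tau_i.
\]
The same $i$ works for at least $D/N_1$ families. Each of them realizes a number within $\tau_i$ of $y\tau_i$, for at least $\sigma M$ integers $y\in[0,M)$. By averaging, there is a set $Y$ of at least $\sigma M/2$ such integers, each served by at least $\sigma D/(2N_1)$ families.

Let $y_*=\max Y\ge\sigma M/4$. The image of $Y$ in $\mathbb Z/y_*\mathbb Z$ has density at least $\sigma/4$. So it generates a subgroup of index at most $4/\sigma$. The Cayley graph of this subgroup has diameter at most $12/\sigma$, because the unit balls about every third vertex of a geodesic are disjoint. Consequently each integer in $[0,y_*]$ is within $4/\sigma$ of a signed sum of at most $26/\sigma$ elements of $Y$.

Since $26/\sigma\le\sigma D/(2N_1)$, the summands can be assigned to distinct families. Thus each $r\in[0,y_*\tau_i]$ is within $\tau:=\tau_i^2$ of an $r'$ such that $-r'\bar\Omega'$ is the class of an ordered product of jumps of total cost at most $1/D$. Moreover $y_*\tau_i\ge\tau^{[4]}$. We correct the remaining element of $[Z,Z]$ at larger times by Lemma \ref{commutators}, and apply \eqref{surgery}.
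\end{proof}

\begin{proof}[Proof of Proposition \ref{rays}]
Put $E=4N_0+1$, $E_1=(E+2)^{\dim\g+2}$ and $T=D^{[E_1^{k+2}]}$. Let $\omega\in\cB$ be the mean of $\alpha$ on $[0,T]$, and let
\[
M=\Big\{\frac1T\int_0^T\psi\,(\alpha-\omega)\,dt:\ |\psi|\le\tfrac12\Big\}\subset V_1\cap V .
\]
This set is convex and symmetric. Also $\omega+M\subset\cB$, since its points are averages of $\alpha$ with the nonnegative weights $1+\psi-\frac1T\int\psi$.

Among $k+1$ consecutive intervals $[\tau,\tau^{[E_1]})$ starting at $D$, one contains no reciprocal of a semi-axis of the John ellipsoid of $M$. Fix that $\tau$. Let $W$ be spanned by $\omega$ and the semi-axes longer than $1/\tau$. Then {\bf(R1)} holds with radius $1/\tau$. Choosing $\psi$ according to the sign of a linear form that vanishes on $W$, we also get
\begin{equation}\label{transversal}
\frac1T\int_0^T\dist(\alpha,W)\,dt\le C/\tau^{[E_1]}.
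\end{equation}

Let $\Pi$ be the projection from $\z$ to $\g/(I(W)\cap[\g,\g])$. This quotient is the direct product of the abelian algebra $W$ and the free nilpotent algebra on $V_1\ominus W$. Among $\dim\g+1$ consecutive intervals $[\tau_*,\tau_*^{[E+2]})$ starting at $\tau$, one contains no reciprocal of a singular value of $\Pi$. Fix that $\tau_*$.

Divide $[0,T]$ into equal intervals $J$ of length $t\asymp\tau_*^{[E+1]}$. For $J=[a,a+t]$ put $\xi_J=\zeta(a+t)^{-1}\zeta(a)$ and $y_J=\int_J\dist(\alpha,W)$. By (a) and the product structure of the quotient,
\[
\Big\|\Pi\xi_J-\int_J\alpha\Big\|\le C(D+y_J)^s\le C(D^s+t^{s-1}y_J).
\]
So, by \eqref{transversal}, the vector $T^{-1}\sum_J\xi_J\in\z$ has norm at most $Ct^{s-1}$, and its image is within $CD^s/t$ of $\omega$.

Discard its components along the singular directions with singular value at most $1/\tau_*^{[E+2]}$. We obtain $\Omega'\in\z$ with $\|\Omega'\|\le C\tau_*$ and $\|\Pi\Omega'-\omega\|\le CD^s/t$. Let $\Omega$ be the point of $\omega+(I(W)\cap[\g,\g])$ nearest to $\Omega'$, and let $\tau_0\asymp\tau_*^2$ be a power of two. Then $\|\Omega-\Omega'\|\le1/\tau_0^{[E]}$.

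Now apply Lemma \ref{jumps}. For the values $r'$ that it provides, $e^{-r'\Omega}$ and $e^{-r'\Omega'}$ are at distance at most $1$. So $x$ is regular, with parameter the power of two given by that lemma.
\end{proof}

\section{Two covering lemmas.}

\begin{lemma}\label{halving}
Let $H$ be a connected subgroup of $G$, with dilations $\Delta_r$ and with balls $P_r$ for a symmetric subadditive homogeneous norm. Let $\beta\ge1$ and $z\in P_\beta$. If $A\subset G$ is bounded and
$A\cap A\Delta_r(P_{1/\beta}zP_{1/\beta})=\emptyset$ for all $r\in[r_1,r_2]$, then
\[
\vol A\le2^{-\log(r_2/r_1)/\log(2\beta^2)}\vol(AP_{2\beta r_2}).
\]
\end{lemma}
\begin{proof}
The set $AP_{r/\beta}$ and its right translate by $\Delta_rz$ are disjoint subsets of $AP_{2\beta r}$ of equal measure. Use this for $r=r_1(2\beta^2)^j$.
\end{proof}

In the next lemma $e^t=e^{tX_0}$. Write points of $G$ as $qe^t$ with $q\in V$, so that $\vol=\nu\otimes dt$ for a Haar measure $\nu$ on $V$. The \emph{shadow} $S(A,r)\subset V$ is the image of $AQ_r$ under $qe^t\mapsto q$. The shadow of a single point has measure $cr^{Q-1}$.

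\begin{lemma}\label{chains}
Given $\beta\ge1$ and $\tau\in(0,1)$, there are $c,\e_1,C>0$ with the following property. Let $z_0,\dots,z_k\in Q_\beta$. Let $\kappa=1$, or let $\kappa=2$ and $z_0\cdots z_k\in[G,G]$. Let $A$ be bounded, $a>0$ and $0<r_-<r_+$. Suppose that for all $p,p'\in A$, all $j$ and all $r\in[r_-,r_+]$:
\begin{enumerate}
\item[(i)] $p^{-1}p'\in\delta_r\big(B(1/\beta)z_jB(1/\beta)\big)$ implies $h(p')\ge h(p)-ar$;
\item[(ii)] $p^{-1}p'\in Q_re^tQ_r$ implies $|t|\le\e_1r$.
\end{enumerate}
Then $A=A'\cup A''$ where, with $\theta=r_-/r_+$,
\begin{align}
\nu(S(A',r_-))&\le C\theta^c\,\nu(S(A,r_+)),\label{sparse}\\
\vol(A''Q_{r_-})&\le C\theta^{-\tau}\big(\theta^\kappa\vol(AQ_{r_+})+ar_-\,\nu(S(A,r_+))\big).\label{flat}
\end{align}
\end{lemma}
\begin{proof}
Let $\Lambda$ be large and $\e_1=1/\Lambda$. Consider two radii $r$ and $\rho=r/\Lambda$ in the given range. Call $p\in A$ \emph{full} if $S(p,r/2)\subset S(A,4\rho)$.

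\emph{Step 1: points that are not full.} For such a $p$, choose $q\in Q_{r/2}$ such that the projection of $pq$ lies outside $S(A,4\rho)$. Then $S(pq,\rho)$ is contained in $S(p,r)$ and misses $S(A,\rho)$. Indeed, if $pqq_1e^t=p'q_2$ with $q_1,q_2\in Q_\rho$, then $|t|\le\rho$ by (ii), and so $pqe^t\in p'Q_{4\rho}$.

Similarly, if $S(p,r)$ meets $S(p',r)$, then $S(p',r)\subset S(p,5r)$. Taking a maximal disjoint family of shadows, we find that the set $P$ of points that are not full satisfies
\begin{equation}\label{holes}
\nu(S(P,r))\le C_\Lambda\big(\nu(S(A,r))-\nu(S(A,\rho))\big).
\end{equation}

\emph{Step 2: full points.} Let $F$ be any set of full points. We claim that
\begin{equation}\label{full}
\vol(FQ_\rho)\le M^{-1}\vol(FQ_r)+C_\Lambda ar\,\nu(S(A,r)),\qquad M=\lfloor c\Lambda^\kappa\rfloor,
\end{equation}
with $c$ independent of $\Lambda$. Repeat the sequence $\delta_{7\beta\rho}z_0,\dots,\delta_{7\beta\rho}z_k$ for $M$ periods. Let $\pi_i$ be its partial products, and let $z$ be the product over one period. We have $|z^m|\le Cm^{1/\kappa}\rho$. So, for $c$ small, all the elements $z^{-m}\pi_i$ with $0\le m<M$ lie in $Q_{r/4}$.

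For $x\in G$ and $0\le m<M$ put $J_m=\{t\in[0,\rho]:xz^me^t\in FQ_\rho\}$. Suppose that $t\in J_m$, say $xz^me^t\in pQ_\rho$ with $p\in F$. Then $x\pi_ie^t\in pQ_{r/2}$ for every $i$. In particular $xe^t\in FQ_r$. By fullness and (ii), all the sets $A_i=A\cap x\pi_iB(7\rho)$ are nonempty.

By (i) we have $\inf_{A_{i+1}}h\ge\sup_{A_i}h-ar$. Moreover $h(x)+J_m\subset h(A_{(k+1)m})$ for every $m$. Therefore any two of the sets $J_m$ overlap in length at most $C_\Lambda ar$, and
\[
\textstyle\sum_m|J_m|\le\big|\{t\in[0,\rho]:xe^t\in FQ_r\}\big|+C_\Lambda ar .
\]
The left side vanishes unless $x\in AQ_re^{[-\rho,0]}$. By (ii) this set has measure at most $2\rho\,\nu(S(A,r))$. Integration in $x$ gives \eqref{full}.

\emph{Step 3: a block of scales.} Put $\eta=\tau/7$, and fix $\Lambda$ so that $2M^{-(1-\eta)}\le\Lambda^{-\kappa(1-2\eta)}$. Consider $n$ consecutive steps, from $r$ down to $r/\Lambda_1$, where $\Lambda_1=\Lambda^n$. Let $A^{1}$ consist of the points that fail to be full at more than $\eta n$ steps, and let $A^{2}$ be the rest.

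The right sides of \eqref{holes} telescope. By Markov's inequality, for $n$ large,
\begin{equation}\label{block1}
\nu(S(A^1,r/\Lambda_1))\le\frac{C_\Lambda}{\eta n}\nu(S(A,r))\le4^{-1/\eta}\nu(S(A,r)).
\end{equation}
Split $A^2$ into at most $2^n$ sets according to the steps at which a point is full. Applying \eqref{full} at those steps and summing, we get
\begin{equation}\label{block2}
\vol(A^2Q_{r/\Lambda_1})\le\Lambda_1^{-\kappa(1-2\eta)}\vol(AQ_r)+Car\,\nu(S(A,r)).
\end{equation}
We also take $n$ so large that $\Lambda_1^\eta\ge4$.

\emph{Step 4: iteration.} The hypotheses pass to subsets, so we can repeat Step 3 on each piece through $b=\lfloor\log(1/\theta)/\log\Lambda_1\rfloor$ blocks. This gives $2^b$ pieces. Let $A'$ be the union of those for which the first alternative occurs more than $\eta b$ times. Then \eqref{block1} gives \eqref{sparse}, with the factor $2^b4^{-b}$.

For any other piece we iterate \eqref{block2}. The main term is at most $C\theta^{\kappa-6\eta}\vol(AQ_{r_+})$. An error term that is followed by $i$ blocks of the second kind arises at a radius at most $r_-\Lambda_1^{2+i+\eta b}$. Its contribution is therefore at most $C\theta^{-3\eta}ar_-\nu(S(A,r_+))$. Since $(b+1)2^b\le\theta^{-\eta}$, summation gives \eqref{flat}.
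\end{proof}

\section{The size of the exceptional set.}

A $D$-regular point $x$ is \emph{$D$-bad} if, for some data as in Definition \ref{regular},
\begin{equation}\label{bad}
u(xz)>u(x)+h(z)+C_2\quad\text{for some }z\in I(\omega),\ |z|\le D.
\end{equation}
The constant $C_2$ is fixed at the end of the next proof.

\begin{proposition}\label{exceptional}
Let $D$ be as in Theorem \ref{local} and $T=D^{[4]}/\sqrt D$. Let $A\subset B(R)$ be a set of $D$-bad points, contained in a ball of radius $T$, on which $u$ takes values in an interval of length $1$. Then $\vol A\le D^{-2}T^{Q-1}$.
\end{proposition}
\begin{proof}
Choose data $\omega(p),W(p),\Omega(p)$ satisfying \eqref{bad} for each $p\in A$. Put
\[
a=1/D^{[3]},\qquad v=u-h.
\]
Any fixed positive power of $1/a$ exceeds any fixed power of $D$. We call a set \emph{negligible} if its measure is at most $a^cT^{Q-1}$, with $c>0$ independent of $D$. We use constants $\tau$, $N$ and $\e$, chosen in this order; $\tau$ is specified in Step 4.

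\emph{Step 1: a graph property and a cone property.} After splitting $A$ into boundedly many parts, we may assume that all the $\omega(p)$ lie in a ball of radius $\e$. For $\bar\omega$ in this ball, $p,p'\in A$ and $\rho\ge D^2$, we claim that
\begin{equation}\label{graph}
p^{-1}p'\in B(\rho)e^{t\bar\omega}B(\rho)\quad\Longrightarrow\quad|t|\le C_3\rho,
\end{equation}
with $C_3$ independent of $\e$, provided $\e$ is small.

If not, we may assume by symmetry that $t=-r$ with $C_3\rho<r\le4T$. Take $r'$ from {\bf(R2)}. After dilation by $1/r$, both $p^{-1}p'$ and $e^{-r'\Omega(p)}$ are close to $e^{-\bar\omega}$. So their distance is an arbitrarily small multiple of $r$, if $C_3$ is large and $\e$ is small. This gives $u(p')\le u(p)-r/2$, a contradiction.

By \eqref{graph}, each coset of $e^{\R\bar\omega}$ meets $A$ in length at most $CD^2$, and
\begin{equation}\label{neighbourhood}
\vol(AB(\rho))\le C\rho\,T^{Q-1}\qquad(D^2\le\rho\le T).
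\end{equation}

Next, let $r\in[D,D^{[4]}]$ and $b\ge1$. Let $\Phi$ be an automorphism that sends all the vectors $X_0+\sum\alpha_jX_j$, $|\alpha_j|\le1$, to within $Cb$ of $r\cB$. By Lemma \ref{access}, {\bf(U1)} and {\bf(R2)}, there is a fixed neighbourhood $O$ of $g_0$ such that
\begin{equation}\label{cone}
v\le v(p)+Cb\quad\text{on }\ p\,e^{-r'\Omega(p)}\Phi(O).
\end{equation}

\emph{Step 2: a scale at which the directions are stable.} Take nested partitions at the scales $\rho_i=a^{-4i}$, $1\le i\le N+1$. By \eqref{neighbourhood}, at most $C(T/\rho_i)^{Q-1}$ cells of level $i$ meet $A$. Put
\[
M(p)=\{y\in W(p)\cap V:\|y\|\le1/D\}+\{y\in V_1\cap V:\|y\|\le a\}.
\]
For a cell $\mathsf c$, let $F(\mathsf c)$ be the convex hull of the sets $\omega(p)+M(p)$, $p\in A\cap\mathsf c$. By {\bf(R1)} it lies within $a$ of $\cB$. Its $k$-dimensional volume is between $ca^k$ and $1$, and it increases with the cell.

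Hence each $p\in A$ lies in a cell $\mathsf c$, of some level $i\le N$, such that passing to the parent multiplies this volume by at most $a^{-2k/N}$. We fix $i$, put $\rho=\rho_i$, and consider only such cells.

In each of them choose $p_0,\dots,p_k\in A\cap\mathsf c$ and $f_j\in\omega(p_j)+M(p_j)$ spanning a simplex of at least half the largest possible volume. Let $\bar\omega$ be the mean of the $\omega(p_j)$. Since $2\omega(p_j)-f_j\in F(\mathsf c)$, the point $\bar\omega$ is the midpoint of the barycentre of the simplex and a point of $F(\mathsf c)$. Define an automorphism $\Psi$ by
\[
\Psi X_0=\bar\omega,\qquad\Psi X_j=c(f_j-f_0)\quad(j\ge1).
\]
For $c=c(k)$ small it sends the vectors $X_0+\sum\alpha_jX_j$ into $F(\mathsf c)$. It preserves $h$, and $\Psi^{-1}F(\mathsf c)$ is bounded. Therefore, for $p\in A\cap\mathsf c$,
\begin{equation}\label{psi}
\begin{gathered}
\|\Psi^{-1}\omega(p)\|\le C,\qquad\|\Psi^{-1}|_{W(p)}\|\le CD,\qquad\|\Psi^{-1}|_{V_1}\|\le C/a,\\
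\Psi Q_r\subset B(C\e^{1/s}r).
\end{gathered}
\end{equation}

In affine coordinates in which the set $F$ of the parent is round, each simplex has width at least $ca^{-2k/N}$. So the cells with a given parent fall into at most $a^{-C/N}$ \emph{types}, within which the $f_j$ and $\omega(p_j)$ agree up to $1/D$ in the coordinates of the simplex. We use a single $\Psi$ and $\bar\omega$ for each type; \eqref{psi} remains true.

Let $r\ge r_1:=D^4/a$ and $\Phi=\Psi\delta_r$. The vector $\Omega(p)-\omega(p)$ is a combination of brackets of length at least two, each with an entry in $W(p)$. So \eqref{psi} gives
$\Phi^{-1}(r'\Omega(p))=\Psi^{-1}\omega(p)+O(1/D)$.
We apply \eqref{cone} with $b=ar$. For $p'\in A$ it yields
\begin{equation}\label{heights}
h(p')\ge h(p)-Car\quad\text{if }\ \|\Phi^{-1}(p^{-1}p')-z(p)\|\le c,
\end{equation}
where $z(p)=e^{-\Psi^{-1}\omega(p)}g_0$ lies in a fixed bounded subset of $V$.

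\emph{Step 3: there are few heights.} For a subset $E$ of $A$ belonging to one type, put
\[
m(E,r)=\vol(E\,\Psi Q_r),\qquad\sigma(E,r)=|\det\Psi|\,\nu(S(\Psi^{-1}E,r)),
\]
where the determinant is taken on $\g$. For $\e$ small, \eqref{graph} and \eqref{psi} show that $\Psi^{-1}E$ satisfies (ii) of Lemma \ref{chains} for $r\ge r_1$. They also give $m(E,r)\le r\sigma(E,r)$ and $\vol E\le CD^2\sigma(E,r)$. If $E$ lies in one cell of level $j$ and $r\le\rho_j$, then $\sigma(E,r)\le C\rho_j^{Q-1}$. We apply Lemma \ref{chains} three times.

First, let $E$ be the part of $A$ in all the cells with a given parent and type. Then
\[
\textstyle\sum_E\sigma(E,\rho_{i+1})\le a^{-C/N}T^{Q-1}.
\]
Put $r_2=D\rho/a$. For $r\ge r_2$, a point $p\in E$ may be replaced in \eqref{heights} by any of the points $p_j$ of its cell. Indeed, $|\Phi^{-1}(p_j^{-1}p)|\le C/D$ and $|h(p_j)-h(p)|\le C\rho\le ar$. So (i) holds, with $Ca$ in place of $a$, for the elements $z_j=z(p_j)$ of a representative cell. By the definition of $\bar\omega$, their product has zero first-layer component.

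We apply the lemma with $\kappa=2$ on $[r_2,r_2/a]$. For $N$ large in terms of $\tau$, the union of the parts $E'$ is negligible, and
\[
\textstyle\sum_Em(E'',r_2)\le a^{1-2\tau}r_2T^{Q-1}.
\]

Second, split each $E''$ into boundedly many parts on which $z(p)$ is nearly constant. By \eqref{heights}, condition (i) holds on each part for all $r\ge r_1$, with all the $z_j$ equal. We apply the lemma with $\kappa=1$ on $[\rho,r_2]$. For $N$ large we again discard a negligible set, and the remaining sets satisfy
\[
\textstyle\sum m(\cdot,\rho)\le a^{1-4\tau}\rho\,T^{Q-1}.
\]
We now fix $N$.

Third, split the remaining sets into their cells. The $C\rho$-neighbourhoods of the cells have bounded overlap, so the last sum grows by a bounded factor. The sum of the shadows $\sigma(\cdot,\rho)$ is now at most $CT^{Q-1}$, with no loss from the number of types. We apply the lemma on $[r_1,\rho]$, with $\kappa=1$ and with $\tau/(4N)$ in place of $\tau$.

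Up to a negligible set, we are left with at most $C(T/\rho)^{Q-1}$ sets $E$, each inside a single cell, such that
\begin{equation}\label{few}
\textstyle\sum_Em(E,r_1)\le Ca^{1-5\tau}r_1T^{Q-1}\le a^{-6\tau}T^{Q-1}.
\end{equation}

\emph{Step 4: large changes of height are rare.} Fix one of these sets $E$. Let $\lambda_j\in[ca,C\e]$ be the singular values of $\Psi$ on $V_1\cap V$, with orthonormal image directions $y_j$. Put $q=a^{-1/(6k+12)}$. For some $1\le i'\le k+1$, the interval $[q^{6i'},q^{6i'+6})$ contains no $1/\lambda_j$. Call $j$ \emph{thick} if $1/\lambda_j<q^{6i'}$, and \emph{thin} otherwise.

Put $r_3=q^{6i'+1}$. For $b\in\{1,D^4\}$ define automorphisms
\[
\Phi_{r,b}X_0=r\bar\omega,\qquad\Phi_{r,b}X_j=\begin{cases}r\lambda_jy_j/\sqrt k&j\text{ thick},\\ b\,y_j&j\text{ thin}.\end{cases}
\]
For $r\in[r_3,r_3q^5]$ we have $ar\le1$, so \eqref{cone} applies to them. In this range $\Phi_{r,b}^{-1}\Psi\delta_r$ and $(\Psi\delta_{r_1})^{-1}\Phi_{r,b}$ are bounded, and $\Phi_{r,b}^{-1}$ has norm at most $C/b$ on $V_1$. By \eqref{psi},
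\begin{equation}\label{Y}
\|\Phi_{r,b}^{-1}(r\Omega(p))\|\le C+CD^2/b\qquad(p\in E).
\end{equation}

Give weight $1$ to $X_0$ and the thick generators, and weight $0$ to the thin ones. The corresponding automorphisms $\Delta_r$ satisfy $\Phi_{r,b}=\Phi_{1,b}\Delta_r$. So the weight-$j$ component of the vector in \eqref{Y} is proportional to $r^{1-j}$. For $r\in[r_3q,r_3q^4]$ it follows that $\Phi_{r,b}^{-1}(r'\Omega(p))$ is within $D^C/q$ of the weight-one component $Y_b(p)$, which does not depend on $r$.

Let $H$ be the sum of the components of positive weight. Let $\tilde P_r$ be the balls of a homogeneous norm on $H$ as in Section 2, scaled so that $e^{X_0}$ has norm $1$, and put $P_r=\tilde P_r\cap V$. The element $z_b(p)=e^{-Y_b(p)}g_0$ lies in $H\cap V$. For $r\in[r_3q,r_3q^4]$, \eqref{cone} becomes
\begin{equation}\label{cone2}
v\big(p\,\Phi_{r,b}(g)\big)\le v(p)+Cb\quad\text{if }g\in G,\ \|g-z_b(p)\|\le1/\beta_b .
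\end{equation}
Here $\|z_b(p)\|\le\beta_b$, where $\beta_b=C$ for $b=D^4$ and $\beta_b=D^C$ for $b=1$. We divide $E$ into $C\beta_b^C$ \emph{classes} on which $z_b(p)$ varies by at most $1/(4\beta_b)$.

Take $b=D^4$ and $r_4=r_3q^2$. Call $p\in E$ \emph{steep} if some $p''\in E\cap p\,\Phi_{r_4,b}(\tilde P_3)$ has $h(p'')<h(p)-D^5$. Let $p,p'$ be steep points of one class, with representative $z$. If $\beta$ is a large constant and $r\in[r_3q^3,r_3q^4]$, then
\[
p'\notin p\,\Phi_{r,b}(P_{1/\beta}zP_{1/\beta}).
\]
Otherwise $h(p')=h(p)$, and the point $p''$ associated with $p'$ satisfies $v(p'')\le v(p)+CD^4$ by \eqref{cone2}. But $v(p'')\ge v(p)+D^5-1$.

By Lemma \ref{halving}, the steep points of $E$ have measure at most $Ca^{c_0}m(E,r_1)$, where $c_0>0$ does not depend on $\tau,N,\e$. We choose $\tau=c_0/7$. By \eqref{few}, the union of all the steep points is negligible.

Let $E^\flat$ be the rest of $E$. Suppose that two points of $E^\flat\Phi_{r_4,b}(P_1)$, coming from $p$ and $p'$, differ by a right factor $e^{t\bar\omega}$. Since $\Phi_{r_4,b}(P_1)\subset B(C\e^{1/s}r_4)$, \eqref{graph} gives $|t|\le r_4$. Thus $p^{-1}p'\in\Phi_{r_4,b}(\tilde P_3)$. As neither point is steep, $|t|=|h(p')-h(p)|\le D^5$. Integrating over the cosets of $e^{\R\bar\omega}$, we obtain
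\begin{equation}\label{thin}
\vol\big(E^\flat\,\Phi_{r_4,D^4}(P_1)\big)\le CD^5\rho^{Q-1}.
\end{equation}

\emph{Step 5: conclusion.} Now take $b=1$, and let $\beta$ be a large fixed power of $D$. Let $p,p'\in E^\flat$ be in one class, with representative $z$, and let $r\in[r_3q,r_4/(2\beta)]$. Suppose that $p'\in p\,\Phi_{r,1}(P_{1/\beta}zP_{1/\beta})$, so that $h(p')=h(p)$.

Let $z'\in I(\omega(p'))$ be given by \eqref{bad}. Since $\|\Phi_{r,1}^{-1}\omega(p')\|\le C/r$, we have $\|\Phi_{r,1}^{-1}z'\|\le D^C/r$. Hence \eqref{cone2} applies to $p'z'$, and
\[
v(p)+C\ge v(p'z')>v(p')+C_2\ge v(p)+C_2-1.
\]
The constant on the left depends only on $k,s,C_0$. We fix $C_2$ so large that this is impossible.

We may therefore apply Lemma \ref{halving} to each of the $D^C$ classes. Since $\Phi_{r_4,1}(P_1)\subset\Phi_{r_4,D^4}(P_1)$ and $\log q=c(\log D)^3$, \eqref{thin} gives
\[
\vol E^\flat\le D^Ce^{-c(\log D)^2}\rho^{Q-1}.
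\]
Summing over $E$ and adding the negligible sets completes the proof.
\end{proof}

\section{Annular decay.}

\begin{proof}[Proof of Theorem \ref{local}]
Fix $D$ and average Proposition \ref{exceptional} over the centres of the balls of radius $T$. A ball that meets $B(R)\cap\{n\le u<n+w\}$ has its centre in $B(2R)\cap\{|u-n|\le D^{[4]}\}$. So the $D$-bad points of the former set have measure at most
\[
CwD^{-2}T^{-1}m_{2R}\big([n-D^{[4]},n+D^{[4]}]\big).
\]
The sum over $D$ is bounded by the last term of \eqref{localineq}. Let $X$ be the set of the remaining points of $B(R)\cap\{n\le u<n+w\}$.

Let $\mathcal N$ be a $K^{-C}$-dense subset of $\cB$ whose cardinality is polynomial in $K$. For $\omega\in\mathcal N$, let $f_\omega(x)$ be the least $\lambda\ge0$ such that
\[
u(xz)\le n+\lambda+h(z)\quad\text{for all }z\in I(\omega)\text{ with }|z|<K/2-\lambda\sqrt K.
\]
By Proposition \ref{rays}, each $x\in X$ has a direction $\omega(x)$ for which \eqref{bad} fails. Let $\omega\in\mathcal N$ be nearest to it. The automorphism that fixes $V_1\cap V$ and sends $\omega$ to $\omega(x)$ moves the points of $B(K)$ by at most $1$. Therefore
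\begin{equation}\label{minf}
\min_{\omega\in\mathcal N}f_\omega(x)\le u(x)-n+C\qquad(x\in X).
\end{equation}

We select a direction at each point by exponential random shifts, as in \cite{MPX}. Let $\xi_\omega$, $\omega\in\mathcal N$, be independent exponential variables of mean $K^{1/10}$. Let $\omega_x$ minimize $f_\omega(x)-\xi_\omega$. We keep $x$ if every other value exceeds the minimum by more than $1$.

By lack of memory, $x$ is discarded with probability at most $K^{-1/10}$. Also $\max\xi_\omega\le K^{1/9}$ with probability at least $1-1/K$. Fix a realization that satisfies this bound and keeps at least a fraction $1-2K^{-1/10}$ of $X$.

Put $t=w+K^{1/8}-1$, and send each kept point $x$ to $y=xe^{-t\omega_x}\in B(R+K)$. By {\bf(U1)} and \eqref{minf},
\[
n-w-K^{1/8}\le u(y)\le n+w+C+K^{1/9}-t<n.
\]
This map is a right translation on each of finitely many pieces. So \eqref{localineq} follows once we show that it is injective.

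Suppose that $xe^{-t\omega}=x'e^{-t\omega'}$, where $\omega=\omega_x\ne\omega'=\omega_{x'}$. For $z\in I(\omega)$ we have
\[
x'z=x\cdot\big(e^{-t\omega}e^{t\omega'}ze^{-t\omega'}\big)\cdot e^{t\omega'}.
\]
The middle factor lies in $I(\omega)$. Its height is $h(z)-t$, and its norm is at most $|z|+\sqrt K$. By {\bf(U1)} we get $f_\omega(x')\le f_\omega(x)+1$. Symmetrically, $f_{\omega'}(x)\le f_{\omega'}(x')+1$. On the other hand, both points were kept, so
\[
\big(f_{\omega'}(x)-f_\omega(x)\big)+\big(f_\omega(x')-f_{\omega'}(x')\big)>2.
\]
This is a contradiction.
\end{proof}

We return to $\cG$, which we may assume noncompact. It is unimodular, since it has polynomial growth. We use Losert's structure theorem \cite{Lo2,Lo3}: \emph{a group satisfying {\bf(H1)} has a continuous homomorphism, with compact kernel and closed cocompact image, into $G_0\rtimes\cK$, where $G_0$ is a connected, simply connected nilpotent Lie group and $\cK$ is a compact group of automorphisms of $G_0$.}

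Write this homomorphism as $g\mapsto(y(g),\kappa(g))$. Choose a $\cK$-invariant complement $V_0$ of the derived algebra of $G_0$, with a $\cK$-invariant inner product. Then $\cG$ acts properly, cocompactly and isometrically for the associated Carnot--Carath\'eodory metric. Hence $y:(\cG,d)\to G_0$ is a quasi-isometry. Let $\iota:G_0\to\cG$ be a quasi-inverse that is constant on the cells of a locally finite Borel partition.

Take $k=\dim V_0$, and $s\ge2$ at least the step of $G_0$. Let $\pi:G\to G_0$ send $X_0$ to $0$ and $X_1,\dots,X_k$ to an orthonormal basis of $V_0$. For $g\in\cG$ and $\lambda>0$ put
\[
u_{g,\lambda}(x)=\lambda^{-1}\varphi\big(g\,\iota(\pi(\delta_\lambda x))\big).
\]
Let $B_d(t)$ be the ball of $\cG$ about the identity, and $\cK_t=\kappa(B_d(t))$. We give the compact Lie group $\cK$ a bi-invariant metric that is Riemannian near the identity. Put $J=L^{10s}$. A scale $\lambda$ is \emph{$K$-good} if $\lambda\ge J^3$ and $\cK_{\lambda J}$ lies within $1/J$ of $\cK_{\lambda/J^2}$.

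\begin{lemma}\label{transfer}
There is $C_0=C_0(\cG,d)$ such that, for $K$ large and $\lambda$ $K$-good, the function $u_{g,\lambda}$ satisfies {\bf(U1)}--{\bf(U2)} for some convex set $\cB$, whenever $\varphi(g)\ge L^2\lambda$.
\end{lemma}

The proof is in the Appendix. The set $\cB$ depends on $\lambda$, which is why the uniformity in Theorem \ref{local} is needed.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: most scales are good.} Fix a large $r$, and consider the integers $j\ge0$ with $2^j\le r/16$. Say that $K$ is \emph{admissible} for $j$ if $2^jJ\le r$ and every $\lambda\in[2^j/w,2^{j+1}/w]$ is $K$-good. Here $J$ and $w$ are the parameters attached to $K$.

Let $A_t$ be the $1/(2J)$-neighbourhood of $\cK_t$. Its Haar measure $|A_t|$ is nondecreasing in $t$ and lies in $[J^{-C},1]$. Suppose that $|A_{2\lambda J}|<2|A_t|$ for $t=\lambda/(2J^2)$. Then every $\kappa\in\cK_{\lambda J}$ satisfies $\kappa A_t\cap A_t\ne\emptyset$, so it lies within $1/J$ of $\cK_{\lambda/J^2}$.

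The measure can double at most $C\log J$ times. Hence a given $K$ fails to be admissible for at most $C(\log J)^2\le C(\log K)^{2m_0}$ values of $j$. Let $K_j$ be the largest admissible power of two. Apart from boundedly many exceptional $j$, it exists and is large enough for Theorem \ref{local} and Lemma \ref{transfer}. Summing over the other $j$, we get
\begin{equation}\label{summable}
\textstyle\sum_jK_j^{-1/10}\le C,
\end{equation}
uniformly in $r$.

\emph{Step 2: iteration.} For $v=2^j$, let $\Theta(v)$ be the supremum of $\mu\{\varphi\in I\}/|I|$ over the intervals
\[
I\subset[r-\sqrt{vr},\,r+\sqrt{vr}),\qquad|I|\ge v.
\]
It suffices to consider intervals that are closed on the left and open on the right. Enlarging $I$ shows that $\Theta(v)\le2\Theta(2v)$, and we use this for the exceptional $j$.

For the other $j$, let $v\le|I|<2v$, $K=K_j$ and $\lambda=|I|/w$. Write $I=\lambda[n,n+w)$. Then \eqref{localineq} holds for $u_{g,\lambda}$, for every $g$. Indeed, if its left side is not zero, then $\varphi(g)\ge r/2\ge L^2\lambda$, and Lemma \ref{transfer} applies.

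We integrate in $g$. By unimodularity, $\mu\{g:u_{g,\lambda}(x)\in I'\}=\mu\{\varphi\in\lambda I'\}$ for every $x$ and every $I'$. After multiplication by $\lambda$, all the intervals on the right side of \eqref{localineq} are admissible in the definition of $\Theta(2v)$. Dividing by $|I|\vol B(R)$, we obtain
\[
(2-2K^{-1/10})\frac{\mu\{\varphi\in I\}}{|I|}\le\Big((1+K/R)^Q(2+K^{-1/8})+\frac CK\Big)\Theta(2v).
\]
Thus $\Theta(v)\le(1+CK_j^{-1/10})\Theta(2v)$. We iterate up to $v\asymp r$ and use \eqref{summable}:
\[
\mu\{r\le\varphi<r+1\}\le\Theta(1)\le\frac Cr\,\mu\{\varphi\le2r\}.
\]
Finally, $\cG$ is quasi-isometric to $G_0$, so $B_d(2r+1)$ is covered by boundedly many right translates of $B_d(r)$. Therefore $\mu\{\varphi\le2r\}\le C\mu\{\varphi\le r\}$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{descent}]
The \emph{complexity} of a subalgebra is the sum of the ranks of its bracket maps, including the inclusion $j=1$. Define $E_0=2$, $b_m=2E_{m-1}+1$ and $E_m=b_mf(b_m)$. A \emph{state of order $m$} is a pair $(Z,D_0)$, with $Z$ of complexity at most $m$ and $D_0\ge K$, such that
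\[
\gamma(t)\in ZB(D_0)\qquad\text{for }t\le D_0^{[E_m]}.
\]
The pair $(G,K)$ is a state. There is no state of order $0$, because $h(\gamma(t))=-t$.

Given a state of order $m$, put $b=b_m$ and $D=D_0^{[b]}$. Choose $\zeta(t)\in Z$ within $D_0$ of $\gamma(t)$ at integer times, and interpolate along one-parameter subgroups of $Z$. This gives (a), with $|\beta|\le CD_0$. We show that if (b) or (c) fails, then there is a state of order $m-1$.

Suppose that (c) fails for $\tau$ and $\ell$. Then $\z'=\ker\ell$ is a subalgebra of smaller complexity, and $\gamma(t)\in Z'B(C\tau)$ for $t\le\tau^{[b]}$. So $(Z',\tau^2)$ is a state of order $m-1$.

Suppose that (b) fails. The orthogonal projections onto subalgebras form a compact real algebraic set, on which the bracket maps are polynomial. Consider the algebraic subset on which no rank exceeds its value at $\z$, and the offending map has strictly smaller rank. The minors that define this subset are $O(1/D)$ at $\z$. For $K$ large the subset is therefore nonempty. By \L ojasiewicz's inequality it contains a subalgebra $\z'$ within $CD^{-c}$ of $\z$.

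For $t\le D_0^{[2E_{m-1}]}$, the norm of $\zeta(t)$ is smaller than any fixed positive power of $D$. So $\zeta(t)\in Z'B(1)$ for these times, and $(Z',D_0^2)$ is a state of order $m-1$.

The process stops after boundedly many steps. Each step replaces $D_0$ by at most $D_0^{[2E_m]}$, and this determines $m_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{transfer}]
We use a quantitative form of Pansu's approximation of horizontal curves by words; compare \cite{Pa,BLD}.

Consider two horizontal curves in $G_0$ with the same starting point and length at most $\ell$. If their projections to $V_0$ stay within $\eta\ell$ of each other, with $\eta\le1$, then their endpoints are within $C\eta^{1/s}\ell$. To see this, lift the curves to $G$ and dilate so that $\ell=1$. An integration by parts shows that their iterated integrals differ by $O(\eta)$.

Let $y_1(g)\in V_0$ be the projection of $y(g)$, so that $y_1(gg')=y_1(g)+\kappa(g)y_1(g')$. Put $\rho=\lambda/J$. Let $\cD$ be the closed convex hull of $\rho^{-1}y_1(B_d(\rho))$, and let $\cB=X_0+\cD$. Since $y$ is a quasi-isometry, $\cD$ lies between two fixed balls about the origin. Moreover, a chain in $\cG$ with steps at most $2\rho$ gives a horizontal curve in $G_0$ with pieces of length at most $C\rho$. All the chains below lie in $B_d(\lambda J)$.

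\emph{Proof of {\bf(U1)}.} Let the curve have velocity $\alpha=\alpha_0X_0+\alpha'$. The gauge of $\cD$ satisfies
$|\alpha'|_{\cD}\le\alpha_0+C_0\dist(\alpha,\R_+\cB)$.
Reparametrize the image of the curve under $\pi\delta_\lambda$ so that its velocity lies in $\cD$, during a time $\ell=\lambda\int|\alpha'|_{\cD}$. Cut it into $m\le\ell/\rho+1\le CL^2J$ pieces, whose projected increments $v_i$ lie in $\rho\cD$.

Choose independent random elements $g_i\in B_d(\rho)$ such that the mean of $y_1(g_i)$ is within $1$ of $v_i$. By Kolmogorov's maximal inequality, for some choice all the partial sums of $y_1(g_i)-v_i$ are $O(\rho\sqrt m)$.

Start from the image under $\iota$ of the initial point and multiply successively by the $g_i$. Before each of them, insert an element of $B_d(\lambda/J^2)$ that brings the $\cK$-component within $1/J$ of the identity. This is possible because $\lambda$ is good.

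The projection of this chain stays within $CL^2\lambda J^{-1/2}$ of that of the curve. So the endpoints are within $CL^2\lambda J^{-1/(2s)}=C\lambda/L^3$. The $d$-length of the chain is at most $m(\rho+\lambda/J^2)\le\ell+\lambda/2$. Since $\varphi$ is $1$-Lipschitz, {\bf(U1)} follows.

\emph{Proof of {\bf(U2)}.} Let $x_0=\iota(\pi(\delta_\lambda x))$. Apply {\bf(H3)} to $gx_0$ and an almost nearest point of $E$. We get a chain $x_0,\dots,x_m$, with $m=\lceil LJ\rceil$ and steps at most $\rho+C$, such that $\varphi(gx_m)\le\varphi(gx_0)-L\lambda+C$.

Write $x_{i-1}=x_ig_i$. Choose $a_i\in B_d(\lambda/J^2)$ with $\kappa(a_i)$ within $1/J$ of $\kappa(x_i)$. Then
\[
y_1(x_{i-1})-y_1(x_i)=\kappa(x_i)y_1(g_i)=y_1(a_ig_i)+O(\rho/J).
\]
By {\bf(H3)}, $a_ig_i$ is within $C\rho/J$ of $B_d(\rho)$. So this increment is within $C\rho/J$ of $\rho v_i$, for some $v_i\in\cD$.

Let $\gamma$ have velocity $-(X_0+v_i)$ on the $i$-th time interval of length $1/J$. The comparison of curves above shows that $\pi\delta_\lambda(x\gamma(L))$ is within $C\lambda/L$ of $y(x_m)$. This gives {\bf(U2)}.
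\end{proof}

\end{document}
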